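\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[The fourth main term for abelian groups]{The fourth main term in the count of finite abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of isomorphism classes of abelian groups of order at most $x$ is
\[
C_1x+C_2x^{1/2}+C_3x^{1/3}+C_4x^{1/4}+O\big(x^{1/4-10^{-5}}\big).
\]
The third term was isolated by Richert in 1952. The best previous error term, $O(x^{1/4+\epsilon})$, is due to Robert and Sargos and just fails to separate the fourth. Our result follows from a power saving over their bound for a general class of sums of the sawtooth function. The proof combines a large value estimate for short exponential sums with a count of near coincidences among the Taylor coefficients of a monomial.
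\end{abstract}

\maketitle

\section{Introduction}

Let $a(n)$ be the number of isomorphism classes of abelian groups of order $n$. This function is multiplicative, and $a(p^k)$ is the number of partitions of $k$. Hence
\[
\sum_{n\ge1}\frac{a(n)}{n^s}=\zeta(s)\zeta(2s)\zeta(3s)\zeta(4s)\cdots\qquad(\Re s>1).
\]
The abelian group problem asks for the asymptotic behavior of $A(x):=\sum_{n\le x}a(n)$. The pole at $s=1/j$ predicts a term $C_jx^{1/j}$, so one studies the remainders
\[
\Delta_r(x):=A(x)-\sum_{j=1}^rC_jx^{1/j},\qquad C_j:=\prod_{i\ne j}\zeta(i/j).
\]
It is conjectured that $\Delta_5(x)\ll x^{1/6+\epsilon}$. Heath-Brown \cite{HB} proved this in mean square, and Balasubramanian and Ramachandra \cite{BR} showed that $1/6$ cannot be lowered. For individual $x$ much less is known, and the basic question is how many of the predicted terms can be separated from the error.

\subsubsection*{Work of Erd\H{o}s, Szekeres, Kendall, Rankin and Richert}
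Erd\H{o}s and Szekeres \cite{ES} obtained the first term in 1934, and Kendall and Rankin \cite{KR} the second in 1947. In 1952 Richert \cite{Ri} obtained the third by proving $\Delta_3(x)\ll x^{3/10+\epsilon}$. Among the later exponents are
\[
\frac7{27},\qquad\frac{105}{407},\qquad\frac{97}{381},\qquad\frac{50}{199},\qquad\frac{55}{219}=0.25114\ldots,
\]
due to Schmidt \cite{Sch}, Srinivasan \cite{Sr}, Kolesnik \cite{Ko}, Liu \cite{Liu}, and Sargos and Wu \cite{SW} respectively. The last two use the method of Fouvry and Iwaniec \cite{FI} for exponential sums with monomials.

\subsubsection*{Work of Robert and Sargos}
In 2006 Robert and Sargos \cite{RS} gave an essentially optimal solution of the spacing problem underlying that method, and deduced
\begin{equation}\label{eq:RS}
\Delta_3(x)\ll x^{1/4+\epsilon}.
\end{equation}
To our knowledge this has remained the best bound. Since their spacing estimate is sharp, it cannot be refined so as to reach the fourth term. The aim of this paper is to establish that term.

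\subsection{The number of finite abelian groups}

\begin{theorem}\label{thm:groups}
For $x\ge1$ we have
\[
A(x)=C_1x+C_2x^{1/2}+C_3x^{1/3}+C_4x^{1/4}+O\big(x^{1/4-10^{-5}}\big).
\]
\end{theorem}

\begin{remark}
As $\zeta$ is negative on $(0,1)$, we have $C_4<0$. Thus $\Delta_3(x)\sim C_4x^{1/4}$. In particular, $\Delta_3(x)$ is negative for all large $x$, and \eqref{eq:RS} holds without the $\epsilon$.
\end{remark}

\subsection{The three-dimensional divisor problem}
The difficulty lies in the first three zeta factors. Put
\[
D(x):=\sum_{n_1n_2^2n_3^3\le x}1,\qquad
\Delta(1,2,3;x):=D(x)-\sum_{j=1}^3x^{1/j}\prod_{\substack{i\le3\\ i\ne j}}\zeta(i/j).
\]
The bound \eqref{eq:RS} comes from the same bound for $\Delta(1,2,3;x)$. We deduce Theorem \ref{thm:groups} from the following application of Theorem \ref{thm:main} below.

\begin{theorem}\label{thm:divisor}
For every $\epsilon>0$ and $x\ge1$ we have $\Delta(1,2,3;x)\ll_\epsilon x^{\frac14-\frac1{24500}+\epsilon}$.
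\end{theorem}

A further application, to finite semisimple rings, is given in the appendix.

\section{Sawtooth sums for a general class of monomials}\label{sec:general}

\subsection{A general class of sums}
Fix $\alpha,\beta>0$. Let $L\ge M\ge N\ge1$ and
\[
f(m,n):=Ym^{-\alpha}n^{-\beta},\qquad\text{where } YM^{-\alpha}N^{-\beta}\asymp L.
\]
Let $V\ge0$ be a smooth function supported in $[1/2,2]^2$. With $\psi(t)=\{t\}-\frac12$, define
\[
\Psi:=\sum_{m,n}V\Big(\frac mM,\frac nN\Big)\psi\big(f(m,n)\big).
\]
This is the rounding error in counting the lattice points under a piece of the surface $l=f(m,n)$. Throughout, implied constants may depend on $\alpha$, $\beta$, $\epsilon$, the constants in the condition on $Y$, and bounds for the derivatives of $V$.

\subsection{Main result on sawtooth sums}
The estimate of Robert and Sargos gives $\Psi\ll(LM^2N^3)^{1/4+\epsilon}$. We save a power for all sizes of the variables.

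\begin{theorem}\label{thm:main}
For every $\epsilon>0$ we have $\Psi\ll(LM^2N^3)^{\frac14-\frac1{24500}+\epsilon}$.
\end{theorem}

\begin{remark}
We have not optimized the saving. Its size is dictated by the configuration $M=N=L^{3/5}$, which needs a separate argument.
\end{remark}

\subsection{Essence of the paper}
The Fourier series of $\psi$ leads to sums of $e(hf(m,n))$. Robert and Sargos treat $h$ and $n$ as parameters and use the fourth moment of the sum over $m$. We instead replace $m$ by $m+j$, with $j$ in a short range, and sum over $h$ and $j$ together. This short sum is governed by the first four Taylor coefficients of $f(\cdot,n)$ at $m$. We prove that it is large only for a small set of coefficients. We also prove that, as $m$ and $n$ both vary, the linear, quadratic and cubic coefficients seldom come close to repeating. Together these facts bound the number of $(m,n)$ at which the short sum is large. No information on the constant coefficient is needed.

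Keeping $h$ inside the short sums, and the division into two spacing problems, go back to Iwaniec and Mozzochi \cite{IM}. For families of sums with a parameter see \cite{Hu96}. The frequencies $(h,hj,hj^2)$ occur in Robert and Sargos \cite{RS02}. They lie on a cone, and we treat them with the wave envelope estimate of Guth and Maldague \cite{GM}, whose work was applied to the circle problem by Li and Yang \cite{LY}. The closest work in technique is that of Cen, Gao, Zhang and Zhang \cite{CGZZ} on the circle problem. They derive from \cite{GM} a distribution estimate with separate fourth and sixth power terms, of which Lemma \ref{lem:large} is a variant. They also count pairs of Taylor coefficients by an elimination with only a quadratic error, as we do in Step 3 of Lemma \ref{lem:pairs}.

This method only recovers the exponent $1/4$ when $M$ and $N$ both equal the square root of the size of the phase. There we use van der Corput's method in two variables, as was done for this problem in \cite{Sr,Ko}. The remaining ranges follow from theorems of Robert and Sargos and of Huxley.

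\subsection{Organization of the paper}
Section \ref{sec:param} fixes notation and Section \ref{sec:prep} states three propositions, which are proved in Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C}. The theorems are deduced in Section \ref{sec:proofs}. Section \ref{sec:app} is the appendix.

\section{Parameters used in the proofs}\label{sec:param}

We write $e(t)=e^{2\pi it}$ and $t^+=\max\{t,0\}$. In a sum, $h\sim H$ means $H\le h<2H$. The letter $\epsilon$ denotes an arbitrarily small positive number, which may change from line to line. In the setting of Section \ref{sec:general} we put
\[
X:=LM^2N^3,\qquad\delta:=\frac1{24500},
\]
and we may assume that $X$ is large. For an integer $H$ with $1\le H\le X$, let
\[
T:=HL,\qquad E(H):=\frac1H\sum_{h\sim H}\bigg|\sum_{m,n}V\Big(\frac mM,\frac nN\Big)e\big(hf(m,n)\big)\bigg|.
\]
Thus $T$ is the size of the phase. Other letters are local to the argument in which they appear.

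\section{Preparation for proving Theorem \ref{thm:main}}\label{sec:prep}

The first proposition is our principal estimate. Its parameter $\rho$ will be the size of the cubic term in the short sums.

\begin{proposition}\label{prop:A}
Let $1\le\rho\le T^{1/4}$ and
\[
\Gamma:=\frac1\rho+\frac1\rho\Big(\frac T{MN}\Big)^{2/3}+\frac{H\rho}N+\frac ML+\frac{HM}N\Big(\frac\rho T\Big)^{2/3}.
\]
Then
\[
E(H)\ll X^\epsilon MN\bigg\{\Big(\frac{\Gamma T}{H^2M^3}\Big)^{1/6}+\Big(\frac{\Gamma T}{M^3}\Big)^{1/4}+\Big(\frac\Gamma{HM}\Big)^{1/4}\bigg\}.
\]
\end{proposition}

The second proposition deals with $M$ and $N$ close to $T^{1/2}$.

\begin{proposition}\label{prop:B}
If $T^{0.49}\le N\le M\le T^{0.51}$, then
\[
E(H)\ll X^\epsilon(MN)^{1/2}\,T^{\frac13-\frac1{672}}\big(1+MT^{-1/2}\big)^{1/2}.
\]
\end{proposition}

The third collects consequences of known results.

\begin{proposition}\label{prop:C}
The following bounds hold.
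\begin{enumerate}[label=(\alph*)]
\item $E(H)\ll NT^{1/2}$.
\item $E(H)\ll X^\epsilon\big\{\big(XT/(MN)\big)^{1/4}+(NT)^{1/2}\big\}$.
\item If $M\ge(LM)^{0.44}$, then $\Psi\ll X^\epsilon N(LM)^{131/416}$.
\end{enumerate}
\end{proposition}

\section{Proof of Proposition \ref{prop:A}}\label{sec:A}

\subsection{Large values of short sums}
We first state the theorem of Guth and Maldague. Let $R$ be large and let
\[
\mathcal C=\{\xi\in\R^3:\xi_1^2+\xi_2^2=\xi_3^2,\ \tfrac12\le|\xi_3|\le1\}.
\]
For each dyadic $s\in[R^{-1/2},1]$, the $s^2$-neighborhood of $\mathcal C$ is partitioned into a family $\mathbf S_s$ of $O(1/s)$ planks $\tau$ of dimensions $1\times s\times s^2$, where $s$ is the angular width. The planks with $s=R^{-1/2}$ are denoted by $\theta$. To each $\tau$ belongs a tiling of $\R^3$ by boxes $U$ of dimensions $s^2R\times sR\times R$, with weights $W_U\ge0$ adapted to them. We write $\langle G\rangle_U=|U|^{-1}\int GW_U$. We need only the properties $\int W_U\ll|U|$ and $\sum_UW_U\ll1$, which give
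\begin{equation}\label{eq:weights}
|\langle G\rangle_U|\ll\|G\|_\infty,\qquad\sum_U|U|\,|\langle G\rangle_U|^2\ll\|G\|_2^2.
\end{equation}

\begin{lemma}[{\cite[Theorem 2]{GM}}]\label{lem:GM}
Let $g$ be a Schwartz function with $\widehat g$ supported in the $R^{-1}$-neighborhood of $\mathcal C$. Put $\widehat{g_\theta}=\widehat g\,\mathbf 1_\theta$ and $G_\tau=\sum_{\theta\subset\tau}|g_\theta|^2$. Then for every $a>0$,
\[
a^4\meas\{|g|>a\}\ll R^\epsilon\sum_s\sum_{\tau\in\mathbf S_s}\sum_U|U|\,\langle G_\tau\rangle_U^2,
\]
where the inner sum is restricted to those $U$ with $\langle G_\tau\rangle_U\gg R^{-\epsilon}a^2s^2$.
\end{lemma}

\begin{lemma}\label{lem:large}
Let $H,J$ be positive integers, $R\ge1$ and $|c_{h,j}|\le1$. Put
\[
F(\mathbf x)=\sum_{h\sim H}\sum_{j=1}^Jc_{h,j}\,e\Big(\frac hH\Big(x_0+x_1\frac jJ+x_2\frac{j^2}{J^2}\Big)\Big).
\]
For every $W>0$, the subset of $[0,H]\times[0,HJ]\times[-R,R]$ on which $|F|>W\sqrt{HJ}$ has measure $\ll(HJ)^\epsilon H^2JR\,\varpi(W)$, where
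\[
\varpi(W):=\frac1{W^6}+\Big(\frac HJ+\frac JR\Big)\frac1{W^4}.
\]
\end{lemma}

\begin{proof}
A translation of $x_2$ can be absorbed into the coefficients. The case $R>J^2$ therefore follows from the case $R=J^2$ by subdivision, because $1/J\le H/J$. Enlarging $R$ by a bounded factor, we may assume that $R$ is a large power of $4$ and that $\ell:=J/\sqrt R\gg1$.

Let $R'=HJR$ and $\Omega=[0,R']^2\times[-R,R]$. By periodicity it suffices to bound the proportion of $\Omega$ on which $|F|>W\sqrt{HJ}$. Choose a Schwartz function $\phi$ with $|\phi|\ge1$ on $\Omega$, $\|\widehat\phi\|_1\ll1$, $\|\phi\|_2^2\ll|\Omega|$, and $\widehat\phi$ supported in $[-c/R',c/R']^2\times[-c/R,c/R]$, where $c$ is a small constant.

The map $(\xi_0,\xi_1,\xi_2)\mapsto(\xi_0-\xi_2,2\xi_1,\xi_0+\xi_2)$ takes the frequency $\xi=\frac hH(1,\frac jJ,\frac{j^2}{J^2})$ to a point of the circular cone with height in $[1,4]$ and angle $2\arctan(j/J)$. After splitting $F$ into two parts according to the height, and making a fixed linear change of variables in each, we may apply Lemma \ref{lem:GM} to $g=\phi F$ with $a=W\sqrt{HJ}$. In the original coordinates,
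\[
g_\theta(\mathbf x)=\sum_\xi c_\xi\,\phi_{\xi,\theta}(\mathbf x)e(\xi\cdot\mathbf x),\qquad\widehat{\phi_{\xi,\theta}}=\widehat\phi\,\mathbf 1_{\theta-\xi}.
\]
Here $\|\phi_{\xi,\theta}\|_\infty\ll1$ and $\|\phi_{\xi,\theta}\|_2^2\ll|\Omega|$. Each $\xi$ occurs for $O(1)$ planks $\theta$, and the $j$ that occur for $\theta\subset\tau\in\mathbf S_s$ lie in an interval of length $O(sJ)$. Note that $sJ\gg1$.

Write $G_\tau=G_\tau'+G_\tau''$, where $G_\tau'=\sum_{\theta\subset\tau}\sum_\xi|c_\xi\phi_{\xi,\theta}|^2$ is the diagonal part. Then
\[
\|G_\tau'\|_\infty\ll sHJ,\qquad\|G_\tau'\|_1\ll sHJ|\Omega|.
\]
Consider first the boxes with $\langle G_\tau\rangle_U\le2\langle G_\tau'\rangle_U$. Such a box occurs in Lemma \ref{lem:GM} only if $sHJ\gg R^{-\epsilon}W^2HJs^2$, that is, $s\ll R^\epsilon W^{-2}$. By \eqref{eq:weights}, for each such $s$ these boxes contribute
\[
\ll\sum_{\tau\in\mathbf S_s}\|G_\tau'\|_2^2\ll s(HJ)^2|\Omega|\ll R^\epsilon W^{-2}(HJ)^2|\Omega|.
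\]
This gives the term $W^{-6}$.

For the other boxes $\langle G_\tau\rangle_U\le2\langle G_\tau''\rangle_U$, so for each $s$ they contribute $\ll\sum_\tau\|G_\tau''\|_2^2$. Expand these norms. Each resulting integral is $O(|\Omega|)$, and by the support of $\widehat\phi$ it vanishes unless
\begin{gather*}
h_1-h_2=h_3-h_4,\qquad h_1j_1-h_2j_2=h_3j_3-h_4j_4,\\
h_1j_1^2-h_2j_2^2-h_3j_3^2+h_4j_4^2\ll H\ell^2.
\end{gather*}
Moreover $(h_1,j_1)\ne(h_2,j_2)$, and $d:=j_1-j_2$ and $d':=j_3-j_4$ are $O(\ell)$. With $r=h_1-h_2$ the second equation reads
\[
r(j_1-j_3)=h_4d'-h_2d.
\]
We count solutions by the divisor bound, omitting factors $(HJ)^\epsilon$.

If $h_2d\ne h_4d'$, we choose $h_2,h_4,d,d',j_1$. Then $r$ and $j_1-j_3$ divide a given nonzero integer. This gives $\ll H^2J\ell^2$ solutions.

If $h_2d=h_4d'$ and $r\ne0$, then $j_1=j_3$. There are $\ll H^2+H\ell$ choices of $(h_2,h_4,d,d')$ and $\ll HJ$ choices of $(r,j_1)$.

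If $h_2d=h_4d'$ and $r=0$, then $d\ne0$. The third condition becomes $h_2d\,(2(j_1-j_3)-d+d')\ll H\ell^2$, so $j_1-j_3\ll\ell^2/|d|$. Summing over $h_2,j_1$ and $d$ gives $\ll HJ\ell^2$ solutions.

The total is $\ll(HJ)^\epsilon(H^3J+H^2J\ell^2)=(HJ)^{2+\epsilon}(H/J+J/R)$. This gives the second term of $\varpi(W)$.
\end{proof}

\subsection{Coincidences among Taylor coefficients}
From now on let
\[
\kappa=(\rho/T)^{1/3},\qquad J=\lfloor\kappa M/8\rfloor,\qquad R=T\kappa^2.
\]
If $J=0$, then $\Gamma T/M^3\ge T/(\rho M^3)\gg1$ and Proposition \ref{prop:A} is trivial. So assume $J\ge1$. Then
\begin{equation}\label{eq:sizes}
J\asymp\kappa M,\qquad R\ge\rho\ge1,\qquad T\kappa^4\le1,\qquad R^2=T\kappa\rho,\qquad JR\asymp\rho M.
\end{equation}
Let $\mathcal B$ be the set of integer points in $[M/4,2M]\times[N/2,2N]$. To $(m,n)\in\mathcal B$ attach the point
\[
\mathbf x(m,n)=\Big(\frac{HJ^i}{i!}\,\partial_m^if(m,n)\Big)_{0\le i\le3}\in(\R/H\Z)\times(\R/HJ\Z)\times\R^2.
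\]
Its last two coordinates have absolute values $\asymp R$ and $\asymp\rho$. Partition this space into unit cubes, and let $P$ be the number of ordered pairs of elements of $\mathcal B$ whose points lie in the same cube.

\begin{lemma}\label{lem:pairs}
We have $P\ll X^\epsilon\rho\,\Gamma P_0$, where $\displaystyle P_0:=\frac{(MN)^2}{HJR\rho}\asymp\frac{MN^2}{H\rho^2}$.
\end{lemma}

\begin{proof}
The assertion is equivalent to
\begin{equation}\label{eq:goal}
P\ll X^\epsilon\bigg\{P_0\Big(1+\Big(\frac T{MN}\Big)^{2/3}+\frac{\rho M}L\Big)+MN\Big(1+\frac JR\Big)\bigg\}.
\end{equation}
Let $(m,n)$, $(m',n')$ be a pair counted by $P$. Put $k=\alpha+2$, $y(n)=(\alpha Yn^{-\beta})^{1/k}$, $t=y(n)/m$ and $t'=y(n')/m'$. Then $t^k\asymp L/M^2$ and
\[
\partial_mf=-mt^k,\qquad\partial_m^2f=(k-1)t^k,\qquad\partial_m^3f=-k(k-1)t^k/m.
\]
Write $q=m'-m$, $d=n'-n$ and
\begin{equation}\label{eq:u}
u=k\log(t/t')=k\log(1+q/m)+\beta\log(1+d/n).
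\end{equation}
Comparing the last three coordinates, we find an integer $z$ such that
\begin{equation}\label{eq:coinc}
\big|m't'^k-mt^k-z\big|\le\frac1{HJ},\qquad u\ll\frac1R,\qquad u+\log\frac{m'}m\ll\frac1\rho.
\end{equation}

There are $O(MN)$ pairs with $q=d=0$. We sort the others into $O(\log^2X)$ dyadic classes according to
\[
\sigma\asymp\frac{|q|}M+\frac{|d|}N,\qquad B\asymp|u|+B_0,\qquad\text{where } B_0:=\Big(\frac\sigma{T\kappa}\Big)^{1/2}.
\]
By \eqref{eq:sizes}--\eqref{eq:coinc} we have $1/M\ll\sigma\ll1/\rho$ and $B\ll1/R$. Fix a small constant $c>0$. By \eqref{eq:u},
\begin{equation}\label{eq:both}
B\le c\sigma\quad\Longrightarrow\quad|q|\asymp\sigma M\ \text{ and }\ |d|\asymp\sigma N.
\end{equation}

\medskip\noindent\textbf{Step 1} (\emph{Counting $m$}).
We claim that in a given class, for given $n,d,q,z$, the number of $m$ is
\begin{equation}\label{eq:m}
\ll\frac M{BT\kappa}.
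\end{equation}
This quantity is $\gg\kappa M\gg1$, because $B\ll1/R$.

Suppose $|u|\ge B_0$, so that $|u|\asymp B$. As $u$ is monotonic in $m$, this confines $m$ to at most two intervals. On each of them the derivative of $m't'^k-mt^k$ with respect to $m$ is $(k-1)(t^k-t'^k)$, which has constant sign and size $\asymp BL/M^2$. By \eqref{eq:coinc} there are $\ll1+M^2/(BLHJ)$ values of $m$, in agreement with \eqref{eq:m}.

Suppose $|u|<B_0$, so that $B\asymp B_0$. If $B>c\sigma$, then $B\ll1/(T\kappa)$ and \eqref{eq:m} is trivial. Otherwise $|\partial u/\partial m|\asymp\sigma/M$ by \eqref{eq:both}, and there are $\ll1+MB_0/\sigma=1+M/(B_0T\kappa)$ values of $m$. This proves the claim.

\medskip\noindent\textbf{Step 2} (\emph{The classes with $B>c\sigma$}).
Here $\sigma\ll1/R$. There are $\ll N(1+\sigma N)\sigma M(1+\sigma L/M)$ choices of $(n,d,q,z)$. By \eqref{eq:m} and \eqref{eq:sizes}, the class contains
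\[
\ll MN\frac JR\Big(1+\frac NR\Big)\Big(1+\frac L{MR}\Big)\asymp MN\frac JR+P_0\frac{\rho M}L+\frac{MN}{H\rho}+\kappa P_0
\]
pairs. This is acceptable for \eqref{eq:goal}.

\medskip\noindent\textbf{Step 3} (\emph{The classes with $B\le c\sigma$}).
We eliminate $m$. Let $\eta=(B/\sigma)^2\le c^2$ and
\[
t_0=\frac{y(n')-y(n)}q=\frac{m't'-mt}q.
\]
Then $t-t_0=m'(t-t')/q$ and $t'-t_0=m(t-t')/q$. Since $t-t'\ll tB$, both are $O(tB/\sigma)$, and so $t_0\asymp t$. Put $\mathcal R(x)=x^k-t_0^k-kt_0^{k-1}(x-t_0)$. Because $m'(t'-t_0)=m(t-t_0)$, the linear terms cancel and
\[
m't'^k-mt^k-qt_0^k=q\mathcal R(t')+m\big(\mathcal R(t')-\mathcal R(t)\big)\ll|q|t^k\eta+Mt^k\frac{B^2}\sigma\ll|q|t^k\eta.
\]
Also $|q|t^k\eta\asymp B^2L/(\sigma M)\gg1/(HJ)$, since $B\gg B_0$. Hence $z=qt_0^k(1+O(\eta))$ by \eqref{eq:coinc}. In particular $z\ne0$ and $|z|\asymp\sigma L/M$. Solving for $q$ gives
\begin{equation}\label{eq:curve}
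|q|=\varphi(n)\big(1+O(\eta)\big),\qquad\varphi(n):=\Big(\frac{|y(n+d)-y(n)|^k}{|z|}\Big)^{1/(k-1)}.
\end{equation}

Fix $d$ and $z$, and put $Q=\sigma M$. For real $n$ with $n,n+d\asymp N$, the function $b(n)=|y(n+d)-y(n)|$ satisfies $-b'\asymp b/N$ and $b''\asymp b/N^2$, as one sees by writing it as an integral of $|y'|$. Since $k/(k-1)>1$, it follows that
\[
\varphi\asymp Q,\qquad-\varphi'\asymp Q/N,\qquad\varphi''\asymp Q/N^2.
\]
We use van der Corput's bound $\sum\psi(g(n))\ll N\lambda^{1/3}+\lambda^{-1/2}$, valid on an interval of length $O(N)$ on which $|g''|\asymp\lambda$. If $N\le Q$, we apply it to $g=\varphi\pm C\eta Q$, and find that \eqref{eq:curve} has
\[
\ll\eta NQ+(NQ)^{1/3}
\]
solutions $(n,q)$. If $N>Q$, the same bound follows by using the inverse function of $\varphi$, whose second derivative is $\asymp N/Q^2$.

As $d,z\ne0$, there are $\ll\sigma^2NL/M$ choices of $(d,z)$. By \eqref{eq:m}, the class contains
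\[
\ll\frac{\sigma^2NL}{BT\kappa}\Big(\frac{B^2MN}\sigma+(\sigma MN)^{1/3}\Big)
\ll\frac{\sigma BMN^2}{H\kappa}+\frac{\sigma^{11/6}NL(MN)^{1/3}}{(T\kappa)^{1/2}}
\]
pairs, where we used $B\gg B_0$ in the second term. Finally, $\sigma\ll1/\rho$ and $B\ll1/R$ show that this is
\[
\ll\frac{MN^2}{H\rho^2}+\frac{NL}{\rho^2}\Big(\frac{MN}T\Big)^{1/3}\asymp P_0\Big(1+\Big(\frac T{MN}\Big)^{2/3}\Big).
\]
This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Remove the absolute values in $E(H)$ by means of coefficients $a_h$ of modulus one, and average over the shifts $m\mapsto m+j$. Since $J\le M/8$, we get
\[
E(H)\le\frac1{HJ}\sum_{(m,n)\in\mathcal B}|S(m,n)|,\qquad
S(m,n):=\sum_{h\sim H}\sum_{j=1}^Ja_hV\Big(\frac{m+j}M,\frac nN\Big)e\big(hf(m+j,n)\big).
\]
Let $\mathbf x$ be any point of the cube containing $\mathbf x(m,n)$. By Taylor's formula and $T\kappa^4\le1$,
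\[
S(m,n)=\sum_{h\sim H}\sum_{j=1}^Ja_h\,\Theta\Big(\frac hH,\frac jJ\Big)e\Big(\frac hH\sum_{i=0}^3x_i\frac{j^i}{J^i}\Big),
\]
where $\Theta$ is smooth on $[0,3]\times[-1,2]$, with derivatives bounded uniformly in $m,n,\mathbf x$. Multiply $\Theta$ by a smooth cutoff equal to $1$ on $[1,2]\times[0,1]$ and expand it in a Fourier series. This gives
\[
|S(m,n)|\ll\sum_{\mathbf k\in\Z^2}(1+|\mathbf k|)^{-4}|F_{\mathbf k}(\mathbf x)|,
\]
where $F_{\mathbf k}$ is the same double sum with $e(k_1h/(3H)+k_2j/(3J))$ in place of $\Theta$. The function $F_{\mathbf k}$ does not depend on $(m,n)$, and for fixed $x_3$ it has the form considered in Lemma \ref{lem:large}.

Let $\mathcal E(W)$ be the set of $(m,n)\in\mathcal B$ with $|S(m,n)|>W\sqrt{HJ}$. At every point of a cube that meets $\mathbf x(\mathcal E(W))$, we have $|F_{\mathbf k}|\gg(1+|\mathbf k|)W\sqrt{HJ}$ for some $\mathbf k$. Apply Lemma \ref{lem:large} with $R$ replaced by a constant multiple, integrate over $x_3\ll\rho$, and sum over $\mathbf k$. We find that there are $\ll X^\epsilon H^2JR\rho\,\varpi(W)$ such cubes. By the Cauchy--Schwarz inequality and Lemma \ref{lem:pairs},
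\[
|\mathcal E(W)|^2\ll X^\epsilon H^2JR\rho\,\varpi(W)P\ll X^\epsilon(MN)^2H\rho\,\Gamma\,\varpi(W).
\]
Together with $|\mathcal E(W)|\ll MN$, this yields
\[
E(H)\le\frac1{\sqrt{HJ}}\int_0^\infty|\mathcal E(W)|\,dW
\ll\frac{X^\epsilon MN}{\sqrt{HJ}}\bigg\{(H\rho\Gamma)^{1/6}+\Big(H\rho\Gamma\Big(\frac HJ+\frac JR\Big)\Big)^{1/4}\bigg\}.
\]
The proposition follows on inserting $J^3\asymp\rho M^3/T$ and $JR\asymp\rho M$.
\end{proof}

\section{Proof of Proposition \ref{prop:B}}\label{sec:B}

We use the following standard consequence of Poisson summation and stationary phase.

\begin{lemma}\label{lem:B}
Let $g$ be real and smooth, with $|g''|\asymp1$, on a fixed bounded interval. Let $v$ be smooth and supported in a fixed compact subset of its interior. Assume that $g$, $v$ and their derivatives are bounded. For $\lambda\gg M\ge1$,
\[
\sum_mv\Big(\frac mM\Big)e\Big(\lambda g\Big(\frac mM\Big)\Big)
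=\frac{e(\pm1/8)M}{\sqrt\lambda}\sum_{k\in\Z}\frac{v(x_k)}{\sqrt{|g''(x_k)|}}\,e\big(\lambda g(x_k)-kMx_k\big)+O(\lambda^{-1/2}),
\]
where $g'(x_k)=kM/\lambda$ and the sign is that of $g''$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:B}]
Fix $h\sim H$, and let $\Sigma$ be the inner sum in $E(H)$. Write $hf(m,n)=T\phi(m/M,n/N)$, so that $\phi(x,y)$ is $x^{-\alpha}y^{-\beta}$ times a constant $\asymp1$. Put
\[
Z=T^{1/336},\qquad Q_1=\lfloor ZMT^{-1/3}\rfloor,\qquad Q_2=\lfloor NT^{-1/3}\rfloor.
\]
The Weyl--van der Corput inequality in two variables gives
\begin{equation}\label{eq:weyl}
|\Sigma|^2\ll\frac{MNT^{2/3}}Z+\frac{MN}{Q_1Q_2}\sum_{\substack{|q_1|<Q_1,\ |q_2|<Q_2\\ \mathbf q\ne\mathbf 0}}|\Sigma(\mathbf q)|.
\end{equation}
Here, with $\mathbf u=(q_1/M,q_2/N)$ and $\mathbf x=(m/M,n/N)$,
\[
\Sigma(\mathbf q)=\sum_{m,n}V(\mathbf x+\mathbf u)V(\mathbf x)e\big(T_1g(\mathbf x)\big),\qquad
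T_1=T|\mathbf u|,\quad g(\mathbf x)=\frac{\phi(\mathbf x+\mathbf u)-\phi(\mathbf x)}{|\mathbf u|}.
\]
Let $C_0$ be a large constant.

\medskip\noindent{\it Case 1.} Assume that $|u_1|\ge C_0T^{-1/3}$. Then $T^{2/3}\le T_1\ll ZT^{2/3}$. On fixed compact sets, $g$ and any fixed number of its derivatives differ by $O(1/C_0)$ from those of the monomial $\pm\partial_x\phi$. Apply Lemma \ref{lem:B} to the sum over $m$. For each of the $O(T_1/M)$ values of $k$ we obtain a smoothly weighted sum over $n$ with phase $T_1g^*(n/N)$. By the implicit function theorem, $g^*(y)$ differs by $O(1/C_0)$, in the same sense, from $c_ky^{-\beta/(\alpha+2)}$ with $|c_k|\asymp1$. If $C_0$ is large enough, the exponent pair $BA^3B(0,1)=(\frac{11}{30},\frac{16}{30})$ therefore applies \cite[Chapter 3]{GK}, and
\[
\Sigma(\mathbf q)\ll T_1^{1/2}(T_1/N)^{11/30}N^{16/30}\ll(ZT^{2/3})^{13/15}N^{1/6}=\frac{T^{2/3}}Z\big(NT^{-1/2}\big)^{1/6}.
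\]

\medskip\noindent{\it Case 2.} Assume that $|u_1|<C_0T^{-1/3}$. There are $\ll Q_1Q_2/Z$ such $\mathbf q$, and they satisfy $T^{0.49}\le T/M\le T_1\ll T^{2/3}$. We show that
\begin{equation}\label{eq:bad}
\Sigma(\mathbf q)\ll T^{2/3+\epsilon}\big(1+MT^{-1/2}\big).
\end{equation}
The Hessian of $g$ may now be singular, so we use a measure estimate. Poisson summation in both variables expresses $\Sigma(\mathbf q)/(MN)$ as a sum of integrals with phases $T_1(g(\mathbf x)-\mathbf p\cdot\mathbf x)$, where $\mathbf p\in(M/T_1)\Z\times(N/T_1)\Z$. Let $\eta=T^\epsilon T_1^{-1/2}$. By repeated integration by parts, the region $|\nabla g-\mathbf p|\gg\eta$, cut off smoothly, is negligible. With $\mathbf e=\mathbf u/|\mathbf u|$ we have $\nabla g=\phi''(\mathbf x)\mathbf e+O(|\mathbf u|)$, and $|\mathbf u|\ll T^{-1/3}\ll\eta$. Hence
\[
\Sigma(\mathbf q)\ll1+MN\sum_{\mathbf p}\meas(\mathcal A_{\mathbf p}),\qquad
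\mathcal A_{\mathbf p}=\{\mathbf x\in[1/2,2]^2:|\phi''(\mathbf x)\mathbf e-\mathbf p|\le C\eta\}.
\]

Put $b_0=\alpha(\alpha+1)$, $b_1=\alpha\beta$, $b_2=\beta(\beta+1)$ and $s=x/y$. Then
\[
\phi''(\mathbf x)\mathbf e=x^{-2}\phi(\mathbf x)\big(b_0e_1+b_1e_2s,\ b_1e_1s+b_2e_2s^2\big).
\]
Since $b_0b_2>b_1^2$, this vector has length $\asymp1$, so only $|\mathbf p|\asymp1$ occurs. For fixed $s$ its length is proportional to $x^{-\alpha-\beta-2}$, which confines $x$ to a set of measure $O(\eta)$. Its direction forces
\[
\Pi(s):=b_0e_1p_2+b_1(e_2p_2-e_1p_1)s-b_2e_2p_1s^2\ll\eta.
\]
Apart from the factors $b_i$, the coefficients of $\Pi$ are those of $(e_1+e_2s)(p_2-p_1s)$, so the largest has size $\asymp1$. The admissible $s$ thus have measure $O(\sqrt\eta)$. They also satisfy $\Pi'(s)^2=\mathcal D+O(\eta)$, where
\[
\mathcal D=b_1^2(e_2p_2-e_1p_1)^2+4b_0b_2e_1e_2p_1p_2
\]
is the discriminant. It follows that $\meas(\mathcal A_{\mathbf p})\ll\eta^2(|\mathcal D|+\eta)^{-1/2}$.

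Choose $i$ with $|e_i|\ge1/2$. Then $\mathcal D$ is quadratic in $p_i$ with leading coefficient $\asymp1$. So $(|\mathcal D|+\eta)^{-1/2}$ has $O(1)$ intervals of monotonicity in $p_i$, and its integral over $p_i\ll1$ is $O(\log T)$. Summing first over $p_i$ and then over the other coordinate, we obtain
\[
\Sigma(\mathbf q)\ll1+MN\eta^2\Big(\frac{T_1^2\log T}{MN}+\eta^{-1/2}\Big(1+\frac{T_1}N\Big)\Big)
\ll T^\epsilon\big(T_1+MNT_1^{-3/4}+MT_1^{1/4}\big).
\]
As $MNT_1^{-3/4}\le T^{1.02-0.3675}\le T^{2/3}$, this proves \eqref{eq:bad}.

\medskip
Inserting both cases into \eqref{eq:weyl} gives $|\Sigma|^2\ll MNT^{2/3+\epsilon}Z^{-1}(1+MT^{-1/2})$, as required.
\end{proof}

\section{Proof of Proposition \ref{prop:C}}\label{sec:C}

We quote two results.

\begin{lemma}[{Robert and Sargos \cite[Theorem 3]{RS}}]\label{lem:RS}
Fix real numbers $a,b,c$ with $abc(c-1)\ne0$. For $H,K,N,F\ge1$,
\[
\sum_{h\sim H}\sum_{k\sim K}\max_{I}\bigg|\sum_{n\in I}e\Big(F\frac{h^ak^bn^c}{H^aK^bN^c}\Big)\bigg|
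\ll(HKN)^{1+\epsilon}\bigg\{\Big(\frac F{HKN^2}\Big)^{1/4}+\frac1{N^{1/2}}+\frac1F\bigg\},
\]
where $I$ runs over the subintervals of $[N,2N)$.
\end{lemma}

\begin{lemma}[{Huxley \cite[Proposition 3]{Hu03}}]\label{lem:Hux}
Fix $\alpha>0$. Let $(LM)^{0.44}\le M\le L$ and $L'\asymp L$. For every interval $I\subset[M/2,2M]$,
\[
\sum_{m\in I}\psi\big(L'(m/M)^{-\alpha}\big)\ll(LM)^{131/416+\epsilon}.
\]
\end{lemma}

This is the case $F(x)=x^{-\alpha}$ of Huxley's estimate. His hypotheses hold because none of $F'$, $F''$, $F'''$ and $F'F'''-3F''^2$ vanishes, and because $0.44>141/328$. See also \cite[Section 6]{GJWY}.

\begin{proof}[Proof of Proposition \ref{prop:C}]
Apply Lemma \ref{lem:B} to the sum over $m$ in $E(H)$. Up to an error $O(T^{-1/2})$, it becomes $MT^{-1/2}$ times a sum over $k\asymp T/M$ with the phase
\[
c_\alpha\big(Yhk^\alpha n^{-\beta}\big)^{1/(\alpha+1)}\asymp T.
\]
The weight is bounded and has bounded variation in $n$. The trivial bound gives (a). Alternatively, sum over $n$ first and remove the weight by partial summation. Lemma \ref{lem:RS}, applied to $O(1)$ dyadic ranges, gives
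\[
E(H)\ll X^\epsilon NT^{1/2}\bigg\{\Big(\frac M{HN^2}\Big)^{1/4}+\frac1{N^{1/2}}+\frac1T\bigg\}
\ll X^\epsilon\big\{(TLMN^2)^{1/4}+(NT)^{1/2}\big\},
\]
which is (b). Part (c) follows from Lemma \ref{lem:Hux} for each $n$ and partial summation.
\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $L=X^\lambda$, $M=X^\mu$ and $N=X^\nu$, so that $\lambda\ge\mu\ge\nu\ge0$ and $\lambda+2\mu+3\nu=1$. If $\mu\ge0.228$ and $\lambda\le0.28$, then Proposition \ref{prop:C}(c) applies. It suffices, because
\[
\nu+\tfrac{131}{416}(\lambda+\mu)\le\tfrac13(1-\lambda-2\mu)+0.315(\lambda+\mu)\le\tfrac13-0.37\mu<0.249.
\]
We may therefore assume that
\begin{equation}\label{eq:notHux}
\mu<0.228\quad\text{or}\quad\lambda>0.28.
\end{equation}

Let $H_1=MNX^{-1/4+\delta}$. If $H_1<1$ the theorem is trivial. Otherwise Vaaler's approximation to $\psi$ \cite{Va} gives $\Psi\ll MN/H_1+\sum_HE(H)$, where $H\le H_1$ runs over powers of two. It remains to prove that
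\begin{equation}\label{eq:target}
E(H)\ll X^{1/4-\delta+\epsilon}\qquad(1\le H\le H_1).
\end{equation}
Write $H=X^\eta$ and $T=X^t$, and put
\[
u=\mu-\nu\ge0,\qquad v=t-\mu-\nu,\qquad w=\mu+\nu-\eta-\tfrac14\ge-\delta,\qquad p=\nu-\eta=\tfrac14-\mu+w.
\]
All the identities below can be checked from
\begin{gather*}
\lambda=\frac14+v+w,\qquad\mu=\frac3{20}+\frac{3u-v-w}5,\qquad\nu=\frac3{20}-\frac{2u+v+w}5,\\
\eta=\frac1{20}+\frac{u-2v-7w}5,\qquad t=\frac3{10}+\frac{u+3v-2w}5.
\end{gather*}

\medskip\noindent\textbf{Case 1:} $\mu+w\ge\frac14+2\delta$. Since $\nu+t/2=\frac38-\frac12(\mu+w)$, Proposition \ref{prop:C}(a) gives \eqref{eq:target}.

\medskip\noindent\textbf{Case 2:} $v\le-4\delta$. Then $T\le MNX^{-4\delta}$. As $MN^2\le X^{1/2}$, Proposition \ref{prop:C}(b) gives \eqref{eq:target}.

\medskip\noindent\textbf{Case 3:} $u\le16\delta$ and $-4\delta\le v\le72\delta$. Here $t\ge\lambda\ge\frac14-5\delta$. The numbers $\mu=(t+u-v)/2$ and $\nu=(t-u-v)/2$ are within $44\delta<0.01t$ of $t/2$. Proposition \ref{prop:B} therefore applies, and gives the exponent
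\[
\frac14+\frac u6-\frac w3+\frac{(u-v)^+}4-\frac t{672}\le\frac14+8\delta-\frac{1/4-5\delta}{672}\le\frac14-\delta.
\]
The last inequality holds because $\delta\le1/24212$.

\medskip\noindent\textbf{Case 4:} None of the above. Thus $\mu+w<\frac14+2\delta$, $v>-4\delta$, and
\begin{equation}\label{eq:away}
u>16\delta\quad\text{or}\quad v>72\delta.
\end{equation}
Put $K=3+11v+4w-13\mu$. If $\mu<0.228$, then $K\ge0.036-48\delta$. If $\lambda>0.28$, then
\[
K\ge-\tfrac14+11(v+w)+6w-26\delta\ge0.08-32\delta.
\]
By \eqref{eq:notHux} and the identity $13(p+v)=\frac14+K+2v+9w$, we conclude that
\begin{equation}\label{eq:K}
K\ge0.03,\qquad p+v\ge0.02.
\end{equation}

Let $r=\frac13v^++\frac12p$. If $v\le0.02$ then $p\ge0$, and in any case $p\ge2w-2\delta\ge-4\delta$. Hence $r\ge0$, and we may use Proposition \ref{prop:A} with $\rho=\min\{X^r,T^{1/4}\}$. Then $\Gamma\ll X^\gamma$, where $\gamma$ is the largest of
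\[
\gamma_1=\tfrac13v^+-\tfrac12p,\qquad\gamma_2=\tfrac23v^+-\tfrac14t,\qquad\gamma_3=-p-v,\qquad\gamma_4=\mu-p+\tfrac23(r-t).
\]
With $\gamma_*=\frac12(p-u-v)$, the three terms in Proposition \ref{prop:A} have exponents at most
\[
\frac14+\frac{\gamma+\gamma_*}6,\qquad\frac14+\frac{\gamma+\gamma_*-2w}4,\qquad\frac14+\frac{\gamma-v}4.
\]
Since $w\ge-\delta$, it is enough to show that $\gamma_i+\gamma_*\le-6\delta$ and $\gamma_i-v\le-4\delta$ for each $i$. These quantities are as follows.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|l|l}
i&\gamma_i+\gamma_*&\gamma_i-v\\ \hline
1&\frac13v^+-\frac12(u+v)&\frac13v^+-\frac12v-\frac12(p+v)\\
2&\frac23v^+-\frac34(u+v)-\frac12\eta&\frac23v^+-v-\frac14t\\
3&-\frac12(p+v)-\frac12u-v&-(p+v)-v\\
4&-\frac1{12}+\frac19(\mu-w-10v+2v^+)&\frac19(2v^+-2v-K)
\end{array}
\]
The first two entries of the middle column are at most $-6\delta$, by \eqref{eq:away}, $v>-4\delta$ and $u,\eta\ge0$. The other six entries are less than $-0.003$, by \eqref{eq:K}, $t\ge\lambda\ge\frac16$ and $\mu\le\frac13$. This proves \eqref{eq:target}, and hence the theorem.
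\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divisor}]
Let $x$ be large and $y\in[x/2,2x]$. Take a smooth $\omega\ge0$, supported in $[1/2,2]$, with $\sum_{i\ge0}\omega(t/2^i)=1$ for $t\ge1$. Then $D(y)$ is the sum of the $O(\log^3x)$ quantities
\[
\sum_{n_1n_2^2n_3^3\le y}\omega\Big(\frac{n_1}{P_1}\Big)\omega\Big(\frac{n_2}{P_2}\Big)\omega\Big(\frac{n_3}{P_3}\Big),
\]
where the $P_i$ are powers of two with $P_1P_2^2P_3^3\le2^7x$. In each of them, rename the $P_i$ as $L\ge M\ge N$ and the corresponding variables as $l,m,n$. Then $LM^2N^3\le P_1P_2^2P_3^3\ll x$. The condition of summation becomes $l\le f(m,n):=(ym^{-a}n^{-b})^{1/c}$, where $(a,b,c)$ is a permutation of $(1,2,3)$. By Euler's summation formula,
\[
\sum_{l\le f}\omega(l/L)=\int_0^f\omega(t/L)\,dt-\omega(f/L)\psi(f)+O(1/L).
\]
Multiply by $\omega(m/M)\omega(n/N)$ and sum over $m,n$. The last term gives $O(MN/L)=O(x^{1/6})$. The middle term vanishes unless $f(M,N)\asymp L$, in which case it gives a sum covered by Theorem \ref{thm:main}. The integral and each of its derivatives with respect to $\log y$ are $O(L)$. Therefore
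\[
\Delta(1,2,3;y)=G(\log y)+O(x^{1/4-\delta+\epsilon})\qquad(x/2\le y\le2x),
\]
where $G$ is smooth and $G^{(i)}\ll_ix^{1+\epsilon}$ for all $i\ge0$.

We need not evaluate $G$. Let $Z=x^{1/100}$. Choose a smooth $\chi$, supported in $[-1,1]$, with $\int\chi=1$ and $\int\chi(t)t^i\,dt=0$ for $1\le i<200$. By Taylor's formula, $G(\log x)=\int\chi(t)G(\log x+t/Z)\,dt+O(1)$. Hence
\[
\Delta(1,2,3;x)=\int\chi(t)\,\Delta(1,2,3;xe^{t/Z})\,dt+O(x^{1/4-\delta+\epsilon}).
\]
By Mellin inversion and a shift of the contour past $s=1,\frac12,\frac13$, the integral equals
\[
\frac1{2\pi i}\int_{(1/6)}\zeta(s)\zeta(2s)\zeta(3s)\Big(\int\chi(t)e^{st/Z}\,dt\Big)x^s\,\frac{ds}s.
\]
The product of zeta functions is $\ll|s|^{1+\epsilon}$ by the convexity bound, and the inner integral decays rapidly for $|s|>Z$. So this is $\ll x^{1/6}Z^2\ll x^{1/5}$, and the proof is complete.
\end{proof}

The fourth main term is produced by the following lemma.

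\begin{lemma}\label{lem:conv}
Let $0<\kappa<1/4$. Suppose that $g(y)\ll\min\{y^{1/3},y^{1/4-\kappa}\}$ for $y>0$, and that $g$ has total variation $O(z)$ on $(0,z]$ for every $z\ge1$. Then for all $x>0$,
\[
\sum_{r\ge1}g(x/r^4)=x^{1/4}\int_0^\infty g(t^{-4})\,dt+O\big(x^{1/(4+4\kappa)}\big).
\]
\end{lemma}

\begin{proof}
This is trivial for $x<1$. For $x\ge1$, put $z=x^{1/(4+4\kappa)}$ and $r_0=(x/z)^{1/4}$. The sum over $r>r_0$ equals $\int_{r_0}^\infty g(x/t^4)\,dt+O(z)$, by the bound on the variation. The sum over $r\le r_0$ and the integral over $(0,r_0)$ are both $\ll x^{1/4-\kappa}r_0^{4\kappa}=x^{1/4}z^{-\kappa}=z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
By Theorem \ref{thm:divisor}, Lemma \ref{lem:conv} applies to $g(y)=\Delta(1,2,3;y)$ with $\kappa=1/24999$. Hence there are constants $c_j$ such that, for all $x>0$,
\begin{equation}\label{eq:D4}
D_4(x):=\sum_{r\ge1}D(x/r^4)=\sum_{j=1}^4c_jx^{1/j}+O\big(x^{1/4-10^{-5}}\big).
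\end{equation}
Write $\prod_{i\ge5}\zeta(is)=\sum_kb(k)k^{-s}$, which converges absolutely for $\Re s>1/5$. Inserting \eqref{eq:D4} into $A(x)=\sum_{k\ge1}b(k)D_4(x/k)$ gives a formula of the same shape for $A(x)$. Its coefficients are determined by the residues of $\prod_i\zeta(is)$ at $s=1,\frac12,\frac13,\frac14$, and so they are $C_1,\dots,C_4$.
\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Finite semisimple rings}
Let $S(x)$ be the number of isomorphism classes of semisimple rings with at most $x$ elements. By Wedderburn's theorems the associated Dirichlet series is $\prod_{r,m\ge1}\zeta(rm^2s)$; see \cite{Kn}. It has a double pole at $s=1/4$, whose contribution can now be separated as well.

\begin{corollary}
There are constants $B_1,\dots,B_5$, with $B_4\ne0$, such that for $x\ge1$,
\[
S(x)=B_1x+B_2x^{1/2}+B_3x^{1/3}+(B_4\log x+B_5)x^{1/4}+O\big(x^{1/4-2\cdot10^{-6}}\big).
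\]
\end{corollary}

\begin{proof}
By \eqref{eq:D4}, Lemma \ref{lem:conv} applies with $\kappa=10^{-5}$ to
\[
g(y)=D_4(y)-\sum_{j\le3}c_jy^{1/j}-c_4y^{1/4}\mathbf 1_{y\ge1}.
\]
Also $\sum_{r\le x^{1/4}}(x/r^4)^{1/4}=x^{1/4}(\frac14\log x+\gamma_0)+O(1)$ for $x\ge1$, where $\gamma_0$ is Euler's constant. So $\sum_rD_4(x/r^4)$ satisfies a formula of the stated shape, and this formula holds trivially for $0<x<1$ too. Finally, $\prod_{r,m}\zeta(rm^2s)$ is $\zeta(s)\zeta(2s)\zeta(3s)\zeta(4s)^2$ times a Dirichlet series with nonnegative coefficients that converges for $\Re s>1/5$. We conclude as in the proof of Theorem \ref{thm:groups}. The constant $B_4$ is a positive multiple of $c_4=\zeta(\frac14)\zeta(\frac12)\zeta(\frac34)$, so it is not zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} R. Balasubramanian and K. Ramachandra, \emph{Some problems of analytic number theory III}, Hardy--Ramanujan J. \textbf{4} (1981), 13--40.

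\bibitem{CGZZ} X. Cen, X. Gao, C. Zhang and J. Zhang, \emph{A new bound for the Gauss circle problem}, arXiv:2610.21730.

\bibitem{ES} P. Erd\H{o}s and G. Szekeres, \emph{\"Uber die Anzahl der Abelschen Gruppen gegebener Ordnung und \"uber ein verwandtes zahlentheoretisches Problem}, Acta Litt. Sci. Szeged \textbf{7} (1934), 95--102.

\bibitem{FI} E. Fouvry and H. Iwaniec, \emph{Exponential sums with monomials}, J. Number Theory \textbf{33} (1989), 311--333.

\bibitem{GK} S. W. Graham and G. Kolesnik, \emph{Van der Corput's Method of Exponential Sums}, Cambridge University Press, 1991.

\bibitem{GJWY} J. Guo, T. Jiang, Z. Wang and X. Yang, \emph{Bessel functions and Weyl's law for balls and spherical shells}, arXiv:2412.14059.

\bibitem{GM} L. Guth and D. Maldague, \emph{Amplitude dependent wave envelope estimates for the cone in $\R^3$}, arXiv:2206.01093.

\bibitem{HB} D. R. Heath-Brown, \emph{The number of Abelian groups of order at most $x$}, Ast\'erisque \textbf{198--200} (1991), 153--163.

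\bibitem{Hu96} M. N. Huxley, \emph{Area, Lattice Points, and Exponential Sums}, Clarendon Press, Oxford, 1996.

\bibitem{Hu03} M. N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London Math. Soc. (3) \textbf{87} (2003), 591--609.

\bibitem{IM} H. Iwaniec and C. J. Mozzochi, \emph{On the divisor and circle problems}, J. Number Theory \textbf{29} (1988), 60--93.

\bibitem{KR} D. G. Kendall and R. A. Rankin, \emph{On the number of Abelian groups of a given order}, Quart. J. Math. Oxford \textbf{18} (1947), 197--208.

\bibitem{Kn} J. Knopfmacher, \emph{Abstract Analytic Number Theory}, North-Holland, 1975.

\bibitem{Ko} G. Kolesnik, \emph{On the number of Abelian groups of a given order}, J. Reine Angew. Math. \textbf{329} (1981), 164--175.

\bibitem{LY} X. Li and X. Yang, \emph{An improvement on Gauss's circle problem and Dirichlet's divisor problem}, arXiv:2308.14859.

\bibitem{Liu} H.-Q. Liu, \emph{On the number of abelian groups of a given order (supplement)}, Acta Arith. \textbf{64} (1993), 285--296.

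\bibitem{Ri} H.-E. Richert, \emph{\"Uber die Anzahl Abelscher Gruppen gegebener Ordnung I}, Math. Z. \textbf{56} (1952), 21--32.

\bibitem{RS02} O. Robert and P. Sargos, \emph{A fourth derivative test for exponential sums}, Compositio Math. \textbf{130} (2002), 275--292.

\bibitem{RS} O. Robert and P. Sargos, \emph{Three-dimensional exponential sums with monomials}, J. Reine Angew. Math. \textbf{591} (2006), 1--20.

\bibitem{SW} P. Sargos and J. Wu, \emph{Multiple exponential sums with monomials and their applications in number theory}, Acta Math. Hungar. \textbf{87} (2000), 333--354.

\bibitem{Sch} P. G. Schmidt, \emph{Zur Anzahl Abelscher Gruppen gegebener Ordnung II}, Acta Arith. \textbf{13} (1968), 405--417.

\bibitem{Sr} B. R. Srinivasan, \emph{On the number of Abelian groups of a given order}, Acta Arith. \textbf{23} (1973), 195--205.

\bibitem{Va} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. \textbf{12} (1985), 183--216.

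\end{thebibliography}

\end{document}
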